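# Sharp global convergence rates for particle systems interacting through hitting times

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaushansky and Reisinger proved that the Euler scheme for a McKean–Vlasov equation with feedback through hitting times has order $1/2-\delta$, on a short interval before any blow-up. We prove rates for every initial law, feedback strength and time horizon, through all blow-ups. The error is $O(h^{1/2})$ in $L^1$ and $O(h^{1/3})$ in the Lévy metric, and both exponents are optimal. At regular times the pointwise error has exact order $h^{1/2}$. The same estimate gives rates for the particle method, uniqueness of physical solutions for every initial law, and the order conjectured by Kaushansky, Reisinger, Shkolnikov and Song for critical densities.

## 1. Introduction

### Setting

Let $\alpha>0$ and $X_t=X_0+B_t$, where $B$ is a standard Brownian motion independent of $X_0\ge0$. A *solution* is a nondecreasing right-continuous function $\Lambda$ with
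$$\Lambda_t=\alpha\mathbb P(\tau\le t),\qquad \tau=\inf\{t\ge0:X_t\le\Lambda_t\}.\tag{1}$$
We set $\Lambda_t=0$ for $t<0$. In the notation of [1], $\Lambda=\alpha L$ and $Y=X-\Lambda$. Equation (1) is also the probabilistic form of the supercooled Stefan problem.

Solutions can jump. A solution is *physical* if, for all $t\ge0$,
$$\Lambda_t-\Lambda_{t-}=J_t:=\inf\{y>0:\alpha\mathbb P(\tau\ge t,\ X_t\le\Lambda_{t-}+y)<y\}.\tag{2}$$

With $t_n=nh$, the scheme of [1] is the recursion
$$\ell_n=\alpha\mathbb P(\sigma<t_n),\qquad \sigma=\min\{t_k:X_{t_k}\le\ell_k\},\qquad \Lambda^h_t=\ell_{\lfloor t/h\rfloor}.\tag{3}$$
Its particle version $\Lambda^{h,N}$ (Algorithm 1 of [1]) replaces $\mathbb P$ by the empirical measure of $N$ independent copies of $X$. We write $\Lambda^{0,N}$ for the continuous-time particle system, defined as the least solution of (1) under this empirical measure.

The Lévy distance, which metrises convergence at continuity points, is
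$$d_L(\Lambda,\Lambda')=\inf\{\delta>0:\ \Lambda_t\le\Lambda'_{t+\delta}+\delta,\ \ \Lambda'_t\le\Lambda_{t+\delta}+\delta\ \text{ for all }t\ge0\}.$$

### Best previous results

Write $f$ for the density of $X_0$, when it exists.

* **Rates in $h$.** Theorem 1 of [1] gives a uniform error $O(h^{1/2-\delta})$ on $[0,T]$. It assumes $f(x)\le Cx^\beta$, a smallness condition on $T$, and that $T$ precedes the explosion time $t_*$. Kaushansky, Reisinger, Shkolnikov and Song [2, Theorem 1.5] treat more general densities on an initial interval without jumps. Their best rate is $\sqrt{h\log(1/h)}$, and they describe the estimate needed for a general global rate as elusive. Cuchiero, Reisinger and Rigger [3] obtain order almost $1/2$ for a Donsker scheme, under conditions that exclude blow-ups.
* **Convergence through jumps.** This is proved in [2, 3], without a rate.
* **Rates in $N$.** Blore, Flynn and Hambly [11] obtain the uniform rate $N^{-1/2}$ for the continuous-time system when $\alpha\|f\|_\infty<1$. For general data, [6] proves convergence of a perturbed system, without a rate.
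* **Well-posedness.** Physical solutions exist [6, 7]. Uniqueness is known under conditions on $f$ [5, 8, 9]. For bounded $f$, it is also known if the least solution is continuous on some interval $(0,\epsilon)$ [10].

To my knowledge, no rate through a blow-up was known, nor was uniqueness for arbitrary initial laws.

### New results

Constants written $C_\alpha$ depend only on $\alpha$.

**Theorem 1 (global rates).** Let $\alpha>0$ and let $X_0\ge0$ have any law.

(a) There is exactly one physical solution $\Lambda$, and $\Lambda^h\le\Lambda$.

(b) For every $h>0$ and every grid time $T>0$,
$$\int_0^T(\Lambda_t-\Lambda^h_t)\,dt\le 5\Lambda_T\big(\Lambda_T+2\sqrt T\big)\sqrt h .$$

(c) $d_L(\Lambda,\Lambda^h)\le C_\alpha h^{1/3}$.

(d) Both exponents are optimal. If $X_0$ is uniform on $[0,\alpha]$, $T>0$ is fixed and $h$ is small, the two errors are at least $\alpha^2\sqrt h/4$ and $ch^{1/3}$ respectively, with $c>0$.

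**Theorem 2 (pointwise rates).** Let $h\le1$. The constants below do not depend on $h$.

(a) If $\Lambda$ is Hölder continuous with exponent $\gamma>1/2$ on a neighbourhood of a compact interval $I$, then $\sup_I(\Lambda-\Lambda^h)\le C\sqrt h$.

(b) If $\Lambda$ is Lipschitz and nonconstant on some interval $[r,t]$, then $\Lambda_t-\Lambda^h_t\ge c\sqrt h$ with $c>0$.

In the setting of [1], $\dot\Lambda_t\le C_Tt^{-(1-\beta)/2}$ on $[0,T]$ for every $T<t_*$ [4, Theorem 1.8]. So **Theorem 1 of [1] holds with $\delta=0$ and without the smallness condition, and this order is exact**.

Theorem 2 also applies after blow-ups. For any initial density with $\Lambda_0<\alpha$, Muñoz [9, Theorem 1.6] shows that $\Lambda$ is smooth, with positive derivative, outside a locally finite subset of $(0,\infty)$. At every other positive time, the error therefore has exact order $\sqrt h$.

**Theorem 3 (particles).** Let $X_0\ge0$ have any law. Let $h\in[0,1]$, $N\ge1$, $z>0$ and $\rho=\sqrt h+z/\sqrt N$. With probability at least $1-4e^{-2z^2}$,
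$$\int_0^T|\Lambda^{h,N}_t-\Lambda_t|\,dt\le C_\alpha(1+T)\rho\quad\text{for all }T,\qquad d_L(\Lambda^{h,N},\Lambda)\le C_\alpha\rho^{2/3}.$$

**Theorem 4 (critical densities).** Suppose that $f$ is bounded and $\alpha f\le1-\psi$ on some interval $(0,x_0]$, where $\psi>0$ and $\psi(x)/x$ is nondecreasing. Put $\Psi(x)=\int_0^x\psi$. There is $T_0>0$ such that, for small $h$,
$$\sup_{[0,T_0]}(\Lambda-\Lambda^h)\le2\Psi^{-1}(32\sqrt h).$$
If $c_1x^\nu\le1-\alpha f(x)\le c_2x^\nu$ near $0$, with $c_1>0$ and $\nu\ge1$, this supremum has exact order $h^{1/(2\nu+2)}$.

This is the order conjectured in [2, Remark 1.7(b)].

### Method

A solution is physical exactly when $F(x)=\alpha\mathbb P(X_\tau\le x)-x$ is nonnegative. The analogous function for the scheme solves the heat equation between grid times. It is nonpositive on the true boundary and small on the numerical one, so the integral of its positive part exceeds that of $F$ by only $O(\sqrt h)$. Itô's formula turns this into a bound on the time between $\tau$ and $\sigma$. No regularity of $\Lambda$ is needed.

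Comparing stopping times through convex functions of the stopped process is a standard device in the Skorokhod embedding problem. Blore and Hambly [10] use the sign supplied by (2) to compare a physical solution with a continuous one.

## 2. Physical solutions

In Sections 2–4 we assume only that $X_0$ is bounded below. This is needed in Section 6.

For any solution, $\tau<\infty$ almost surely and $\Lambda_t\uparrow\alpha$. Also $X_\tau\le\Lambda_\tau$, and $X_\tau\ge\Lambda_t$ on $\{\tau>t\}$. For $x<\alpha$ define
$$F(x)=\alpha\mathbb P(X_\tau\le x)-x,\qquad s(x)=\min\{t\ge0:\Lambda_t\ge x\}.$$
Then
$$\{X_\tau>x\}\subseteq\{\tau\ge s(x),\ X_{s(x)}>x\}.\tag{4}$$
Indeed, $X_\tau>x$ gives $\Lambda_\tau>x$ and hence $\tau\ge s(x)$. If $\tau>s(x)$, then $X_{s(x)}>\Lambda_{s(x)}\ge x$.

**Lemma 5.** A solution is physical if and only if $F\ge0$ on $(-\infty,\alpha)$.

*Proof.* Suppose that $\Lambda$ is physical. The case $x\le0$ is trivial. For $x>0$ and $s=s(x)$ we have $\Lambda_{s-}\le x\le\Lambda_s$. By (4) and (2),
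$$\alpha\mathbb P(X_\tau\le x)\ge\Lambda_{s-}+\alpha\mathbb P(\tau\ge s,\ X_s\le x)\ge x.$$

Conversely, suppose that $F\ge0$. For $\Lambda_{t-}<x<\Lambda_t$, the event $\{X_\tau\le x\}$ forces $\tau\le t$. Hence $x\le\Lambda_{t-}+\alpha\mathbb P(\tau\ge t,X_t\le x)$, which gives $\Lambda_t-\Lambda_{t-}\le J_t$.

The reverse inequality holds for every solution (compare [4, Proposition 1.2]). Suppose that it fails at $t$. Then, for some $y_0>0$,
$$G(y):=\alpha\mathbb P(\tau>t,\ X_t\le\Lambda_t+y)\ge y\qquad(0\le y\le y_0).$$
Put $\lambda_u=\Lambda_{t+u}-\Lambda_t$, $W_u=B_t-B_{t+u}$ and $\xi_u=\max_{r\le u}(\lambda_r+W_r)$. By (1),
$$\lambda_u=\mathbb EG(\xi_u)\ge\mathbb E\xi_u-\mathbb E(\xi_u-y_0)^+.$$
For large $n$ we have $\lambda_{1/n}\le\min(1,y_0/2)$. By the pigeonhole principle, some $u\in[n^{-2},n^{-1}]$ satisfies $\lambda_u-\lambda_{u-n^{-2}}\le1/n$. For this $u$,
$$\mathbb E\xi_u\ge\lambda_u+\mathbb E(W_{u-n^{-2}}-W_u-1/n)^+=\lambda_u+c/n$$
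with an absolute constant $c>0$. But
$$\mathbb E(\xi_u-y_0)^+\le\mathbb E\Big(\max_{r\le1/n}W_r-y_0/2\Big)^+=o(1/n),$$
a contradiction. ∎

For completeness we prove existence in this generality, using nested grids as in [3].

**Lemma 6.** A physical solution exists.

*Proof.* Let $\sigma_j$ be the stopping time in (3) for $h=2^{-j}$. It is almost surely finite. Induction over the coarser grid shows that halving $h$ can only increase the barrier at common grid points. So $\sigma_j$ decreases to a limit $\sigma_\infty$.

Put $\Lambda_t=\alpha\mathbb P(\sigma_\infty\le t)$, and let $\tau$ be its hitting time as in (1). At a dyadic time $t$, the discrete barriers $\alpha\mathbb P(\sigma_j<t)$ increase to $\Lambda_{t-}$. Thus $\tau\le\sigma_\infty$.

By the strong Markov property, there are almost surely dyadic times $t>\tau$, arbitrarily close to $\tau$, with $X_t<X_\tau\le\Lambda_{t-}$. Each such $t$ satisfies $\sigma_j\le t$ for large $j$. Hence $\tau=\sigma_\infty$, and $\Lambda$ is a solution.

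Given $x\in[0,\alpha)$ and $j$, choose $n$ with $\ell_n\le x<\ell_{n+1}$. Then
$$\alpha\mathbb P(X_{\sigma_j}\le x)\ge\alpha\mathbb P(\sigma_j\le t_n)=\ell_{n+1}>x.$$
Since $X_{\sigma_j}\to X_\tau$, the portmanteau theorem gives $F(x)\ge0$. Lemma 5 completes the proof. ∎

## 3. The main estimate

Let $\Lambda$ be any physical solution. We allow a defect $\varepsilon\ge0$ in the scheme:
$$\ell_n=\alpha\mathbb P(\sigma<t_n)-\varepsilon,\qquad\sigma=\min\{t_k:X_{t_k}\le\ell_k\},\qquad \ell(t)=\ell_{\lfloor t/h\rfloor}.$$

We record three facts. First, if $\ell_k\le\Lambda_{t_k}$ for all $k\le n$, then $\{\sigma\le t_n\}\subseteq\{\tau\le t_n\}$. Induction gives
$$\tau\le\sigma,\qquad-\varepsilon=\ell_0\le\ell_n\le\ell_{n+1}\le\Lambda_{t_n}-\varepsilon.\tag{5}$$

Second,
$$\alpha\mathbb P(\sigma>t_n,\ X_t\le\ell_n)\le\alpha\mathbb P(\sigma=t_{n+1})=\ell_{n+2}-\ell_{n+1}\qquad(t_n\le t\le t_{n+1}).\tag{6}$$
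This is clear for $t=t_{n+1}$. The left side is nondecreasing in $t$, because $X_{t_n}>\ell_n$ on $\{\sigma>t_n\}$.

Third, put $\mu=\sqrt{2h/\pi}$. The Gaussian tail is log-concave, so the mean excess over a level $y\ge0$ is largest at $y=0$. Thus
$$\mathbb E(B_u-y)^+\le\mu\,\mathbb P(B_u\ge y)\qquad(y\ge0,\ 0<u\le h).\tag{7}$$

Fix $T=t_M$ with $M\ge1$, and set
$$b=\Lambda_T,\qquad\eta=3b\mu+\varepsilon(b+\varepsilon),$$
$$p_n(x)=\alpha-\varepsilon-x-\alpha\mathbb P(\sigma\ge t_n,\ X_{t_n}>x).$$
Define $q$ on $(-\varepsilon,b)$ by $q=p_n$ on $(\ell_{n-1},\ell_n]$ for $1\le n<M$, and $q=p_M$ on $(\ell_{M-1},b)$.

**Proposition 7.** Let $\phi:(-\infty,b]\to[0,1]$ be concave and Lipschitz, and put $\Phi(y)=\int_{y\wedge b}^b\phi$. Then
$$\int_{-\varepsilon}^b\phi\,q^+\le\int_{-\varepsilon}^b\phi F+2b\mu,\tag{8}$$
$$\alpha\mathbb E\big[\Phi(X_{\sigma\wedge T})-\Phi(X_{\tau\wedge T})\big]+\int_{-\varepsilon}^b\phi\,q^-\le\eta.\tag{9}$$

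*Proof.* **Step 1: boundary values.** Write $b_n=\Lambda_{t_n}$ and $d_n=\ell_{n+2}-\ell_n$. Fix $n<M$. For $t\in[t_n,t_{n+1}]$ and $x\in\mathbb R$ put
$$p(t,x)=\alpha-\varepsilon-x-\alpha\mathbb P(\sigma>t_n,\ X_t>x).$$
For $t>t_n$ this function is smooth and solves $\partial_tp=\frac12\partial_{xx}p$. Moreover $p(t_{n+1},\cdot)=p_{n+1}$, and $p(t_n,x)=p_n(x)$ for $x\ge\ell_n$. It satisfies three inequalities.

* We have $p(t,\Lambda_t)\le0$. Indeed, $\{\tau>t\}\subseteq\{\sigma>t_n,X_t>\Lambda_t\}$ and $\alpha\mathbb P(\tau>t)=\alpha-\Lambda_t$.
* By (6), $p(t,\ell_n)=\ell_{n+1}-\ell_n+\alpha\mathbb P(\sigma>t_n,X_t\le\ell_n)\le d_n$.
* If $b_n<x<b_{n+1}$, then $s(x)\in(t_n,t_{n+1}]$, and (4) and (5) give $p(s(x),x)\le F(x)$. Since $F\ge0$,
$$p(s(x),x)^+\le F(x).\tag{10}$$

In the same way, (4) gives $p_0^+\le F$ on $(-\infty,b_0)$.

**Step 2: the positive part.** We use the argument behind Kato's inequality. The function
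$$k(t,x)=2d_n\,\mathbb P(B_{t-t_n}>x-\ell_n)$$
is a nonnegative solution of the heat equation for $t>t_n$. It equals $d_n$ at $x=\ell_n$, and $\int_{\ell_n}^\infty k(t_{n+1},x)\,dx=d_n\mu$.

Let $j$ be smooth and convex with $0\le j(z)\le z^+$, and put $v=j(p-k)$. Then $\partial_tv\le\frac12\partial_{xx}v$. By Step 1, $p-k\le0$ at $x=\ell_n$ and at $x=\Lambda_t$. So $v$ and $\partial_xv$ vanish at both points. Integrating by parts twice and using the concavity of $\phi$,
$$\int_{\ell_n}^{\Lambda_t}\phi\,\partial_tv\,dx\le\frac12\int_{(\ell_n,\Lambda_t)}v\;\phi''(dx)\le0 .$$
Integrate over $t\in[r,t_{n+1}]$, where $r>t_n$. Since $x\le\Lambda_t$ is equivalent to $s(x)\le t$, Fubini's theorem gives
$$\int_{\ell_n}^{b_{n+1}}\phi(x)\,v(t_{n+1},x)\,dx\le\int_{\ell_n}^{b_{n+1}}\phi(x)\,v(r\vee s(x),x)\,dx .$$

On the left, let $j(z)$ tend to $z^+$ and use $p^+\le(p-k)^++k$. On the right, use $v\le p^+$ and let $r\downarrow t_n$. Here $p(r,x)\to p(t_n,x)$ boundedly, for all but countably many $x$ in the range of integration. With (10) we obtain
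$$\int_{\ell_n}^{b_{n+1}}\phi\,p_{n+1}^+\le\int_{\ell_n}^{b_n}\phi\,p_n^++\int_{b_n}^{b_{n+1}}\phi F+d_n\mu .$$
Sum over $0\le n<M$ and cancel the integrals over $(\ell_n,b_n)$ for $1\le n<M$. What remains on the left is $\int\phi q^+$. Since $p_0^+\le F$ below $b_0$, and $\sum d_n\le2b$ by (5), this proves (8).

**Step 3: the stopped laws.** Define the overshoot term
$$R(x)=\alpha\sum_{i=0}^{M-1}\mathbb P(\sigma>t_i,\ X_{t_{i+1}}\le x\le\ell_i).$$
By (7), (6) and (5),
$$\int_{\mathbb R}R=\alpha\sum_i\mathbb E\big[(\ell_i-X_{t_{i+1}})^+;\ \sigma>t_i\big]\le\mu\sum_i(\ell_{i+2}-\ell_{i+1})\le b\mu .$$

Let $n<M$ and $x\le\ell_n$. Suppose that $\sigma\ge t_n$, $X_{t_n}>x$ and $X_{\sigma\wedge T}\le x$. Then $\sigma\wedge T=t_{i+1}$ for some $i\ge n$, so one of the events in $R(x)$ occurs. Therefore
$$\alpha\mathbb P(X_{\sigma\wedge T}\le x)\le x+\varepsilon+p_n(x)+R(x).\tag{11}$$
For $n=M$ the three conditions are incompatible, so (11) holds for every $x$.

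For $x<b$, the event $\{X_\tau\le x\}$ forces $\tau\le T$. Hence $\alpha\mathbb P(X_{\tau\wedge T}\le x)\ge x+F(x)$. For $x\le-\varepsilon$ we also have
$$\alpha\mathbb P(X_{\tau\wedge T}\le x)\ge\alpha\mathbb P(X_0\le x)=x+\varepsilon+p_0(x).$$
Subtracting from (11), we get for all $x<b$
$$\alpha\mathbb P(X_{\sigma\wedge T}\le x)-\alpha\mathbb P(X_{\tau\wedge T}\le x)\le R(x)+\big(q(x)-F(x)+\varepsilon\big)\mathbf 1_{\{x>-\varepsilon\}} .$$
Multiply by $\phi$ and integrate, using $\mathbb E\Phi(Z)=\int_{-\infty}^b\phi(x)\mathbb P(Z\le x)\,dx$. Both expectations are finite because $X_0$ is bounded below. Now (8) gives (9). ∎

## 4. Global rates

Put
$$D(t)=\alpha\mathbb P(\tau\le t<\sigma).$$

**Proposition 8.** For grid times $0\le S<T$,
$$\int_S^T(\Lambda_t-\ell(t))\,dt\le2(\eta+h)\big(\Lambda_T-\ell(S)\big)+2\sqrt e\,\eta\sqrt{T-S}+\varepsilon(T-S).\tag{12}$$

*Proof.* Put $a=\ell(S)$. For $t\in[t_n,t_{n+1})$,
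$$\Lambda_t-\ell(t)=D(t)+\varepsilon+(\ell_{n+1}-\ell_n).$$
The last two terms contribute at most $\varepsilon(T-S)+h(b-a)$. We split $\int_S^TD$ according to the position of $X_t$.

*The part $X_t\le a$.* By (6) and (5), this contributes at most $h(b-a)$.

*The part $a<X_t\le b$.* If $a<b$, take $\phi(x)=\min\{1,(b-x)/(b-a)\}$. Then $\Phi$ is $C^1$ and $\Phi''=\mathbf 1_{(a,b)}/(b-a)$. By Itô's formula and (9),
$$\alpha\mathbb E\int_{\tau\wedge T}^{\sigma\wedge T}\mathbf 1_{\{a<X_t\le b\}}\,dt\le2\eta(b-a).$$

*The part $X_t>b$.* Let $\mathcal L$ be the local time of $X$ at $b$. Tanaka's formula and (9) with $\phi=1$ give
$$\alpha\mathbb E[\mathcal L_{\sigma\wedge T}-\mathcal L_{\tau\wedge T}]\le2\eta.$$
Set
$$\lambda=(T-S)^{-1/2},\qquad\chi(t)=e^{-\lambda^2(t-S)^+/2},\qquad Z_t=\chi(t)\big(1-e^{-\lambda(X_t-b)^+}\big).$$
By the Itô–Tanaka formula, the martingale part of $Z$ has a bounded integrand, and the finite-variation part of $dZ_t$ is at most
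$$\tfrac\lambda2\,d\mathcal L_t-\tfrac{\lambda^2}2\chi(t)\mathbf 1_{\{t>S,\ X_t>b\}}\,dt .$$
Also $Z_{\sigma\wedge T}\ge Z_{\tau\wedge T}$: either $\tau\le T$ and $Z_\tau=0$, or both times equal $T$. Since $\chi\ge e^{-1/2}$ on $[0,T]$, taking expectations gives
$$\frac{\lambda^2}{2\sqrt e}\int_S^T\alpha\mathbb P(\tau\le t<\sigma,\ X_t>b)\,dt\le\lambda\eta .$$
Adding the contributions proves (12). ∎

**Proof of Theorem 1(a) and (b).** Take $\varepsilon=0$ and $S=0$ in (12), and use $h\le\sqrt{hT}$. The right side is at most
$$b\sqrt h\,\Big(6\sqrt{2/\pi}\;b+\big(2+6\sqrt{2e/\pi}\big)\sqrt T\Big)\le b\sqrt h\,\big(5b+10\sqrt T\big).$$
So (b) holds for every physical solution. The scheme does not depend on which solution was chosen. Letting $h\to0$ shows that any two physical solutions agree almost everywhere, and hence everywhere by right-continuity. Lemma 6 and (5) give the rest of (a). ∎

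*Remark.* The proof of (12) uses (1) only on $[0,T]$, and $F\ge0$ only below $\Lambda_T$. Suppose that $X_0\ge0$ and that a solution is continuous on $[0,T]$ with $\Lambda_0=0$. Then $X_\tau=\Lambda_\tau$ on $\{\tau\le T\}$, and so
$$F=0\quad\text{on }[0,\Lambda_T).\tag{13}$$
In particular, the local solution used in [1] coincides with the physical solution before $t_*$.

**Corollary 9.** Let $h\le1$, $\varepsilon\le2\alpha$ and $\rho=\sqrt h+\varepsilon$. For all $T,t\ge0$,
$$\int_0^T(\Lambda_r-\ell(r))\,dr\le C_\alpha(1+T)\rho,\qquad\Lambda_t\le\ell\big(t+C_\alpha\rho^{2/3}\big)+C_\alpha\rho^{2/3}.$$

*Proof.* We have $\eta+h\le C_\alpha\rho$, uniformly in $T$. The first bound follows from (12) after rounding $T$ up to the grid.

For the second, we may assume $\rho\le1$. Choose a multiple $\Delta$ of $h$ in $[\rho^{2/3},2\rho^{2/3}]$. Let $S$ be a grid time with $\Lambda_S>\ell(S+4\Delta)$. For $i=0,1,2$ put
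$$S_i=S+(2-i)\Delta,\qquad T_i=S+(2+i)\Delta,\qquad w_i=\Lambda_{T_i}-\ell(S_i).$$
Let $i\in\{0,1\}$. The nonnegative function $\Lambda-\ell$ is at least $\Lambda_S-\ell(S_i)$ on $[S_{i+1},S_i]$. It is at least $\Lambda_{T_i}-\ell(S+4\Delta)$ on $[T_i,T_{i+1}]$. Its integral over $[S_{i+1},T_{i+1}]$ is therefore at least $\Delta w_i$. By (12),
$$w_i\le C_\alpha\frac\rho\Delta\big(w_{i+1}+\sqrt\Delta+\Delta\big)\le C_\alpha\rho^{1/3}\big(w_{i+1}+\rho^{1/3}\big).$$
Since $w_2\le3\alpha$, we get $w_1\le C_\alpha\rho^{1/3}$ and then $w_0\le C_\alpha\rho^{2/3}$.

As $\Lambda_S-\ell(S+4\Delta)\le w_0$, every grid time $S$ satisfies $\Lambda_S\le\ell(S+4\Delta)+C_\alpha\rho^{2/3}$. Rounding $t$ up to the grid finishes the proof. ∎

Taking $\varepsilon=0$ proves **Theorem 1(c)**. The case $h>1$ is trivial because $d_L\le\alpha$.

## 5. Proof of Theorem 2

Here $\varepsilon=0$. We first prove a standard random walk bound: for $y\ge0$ and $0\le r<u$,
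$$\mathbb P\big(y+B_{t_k}-B_r>0\text{ for all }t_k\in(r,u]\big)\le\frac{4(y+\sqrt h)}{\sqrt{u-r}}.\tag{14}$$
This is trivial if $u-r\le2h$. Otherwise call the event $A$, let $u'$ be the last grid time in $(r,u]$, and put $W=y+B_{u'}-B_r$.

Stop the walk at its first nonpositive value. By (7) the expected overshoot is at most $\mu$, so optional stopping gives $\mathbb E[W^+\mathbf 1_A]\le y+\mu$. Both $W^+$ and $\mathbf 1_A$ are nondecreasing functions of the independent increments. Harris's inequality then gives
$$\mathbb E[W^+\mathbf 1_A]\ge\mathbb E[W^+]\,\mathbb P(A)\ge\sqrt{\frac{u-r}{4\pi}}\;\mathbb P(A).$$
This proves (14).

**Part (a).** Let $I=[T_1,T_2]$, and set $D=0$ at negative times. Choose $\delta>0$ so that $\Lambda$ is $\gamma$-Hölder on $[T_1-3\delta,T_2]$ and
$$\int_{(u-\delta,u]}\frac{d\Lambda_r}{\sqrt{u-r}}\le\frac18\qquad\text{for all }u\in[T_1-2\delta,T_2].$$
This is possible because a dyadic decomposition bounds the integral by $C\delta^{\gamma-1/2}$.

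Fix $t\in[T_1-\delta,T_2]$. Since $D\le\Lambda-\Lambda^h$, Theorem 1(b) provides $r_0\in[t-\delta,t]$ with $D(r_0)\le C\sqrt h$.

On $\{\tau=r\}$ we have $X_r\le\Lambda_r$. At each grid time $t_k>r$ we have $\ell_k\ge\alpha\mathbb P(\sigma\le r)=\Lambda_r-D(r)$. So the strong Markov property and (14) give, for $u\in[r_0,t]$,
$$D(u)\le D(r_0)+\alpha\mathbb P(r_0<\tau\le u<\sigma)\le D(r_0)+4\int_{(r_0,u]}\frac{D(r)+\sqrt h}{\sqrt{u-r}}\,d\Lambda_r .$$
Taking the supremum over $u$ yields $\sup_{[r_0,t]}D\le2D(r_0)+\sqrt h$. Hence $D\le C\sqrt h$ on $[T_1-\delta,T_2]$.

Finally, $\Lambda^h_t=\alpha\mathbb P(\sigma\le t-h)$. For $t\in I$ and $h\le\delta$ it follows that
$$\Lambda_t-\Lambda^h_t=\Lambda_t-\Lambda_{t-h}+D(t-h)\le C\sqrt h .$$
The case $h>\delta$ is trivial.

**Part (b).** Let $K$ be the Lipschitz constant. On $\{r<\tau\le t\}$ we have $X_\tau=\Lambda_\tau$, and $\tau$ is almost surely not a grid time. Put $Z_u=B_u-B_\tau-K(u-\tau)$ for $u\ge\tau$. If $Z>0$ at all grid times in $(\tau,t]$, then $\sigma>t$.

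Condition on the past at $\tau$. With probability at least $\mathbb P(B_1>K+1)^2$, the process $Z$ is positive at the first grid time after $\tau$ and exceeds $\sqrt h$ at the second. A Brownian motion with drift $-K$ started above $\sqrt h$ stays positive for time $t$ with probability at least $c\sqrt h$. Therefore
$$\Lambda_t-\Lambda_t^h\ge D(t)\ge c'(\Lambda_t-\Lambda_r)\sqrt h.\qquad∎$$

## 6. Proof of Theorem 3

We enclose the particle system between deterministic barriers, as [11] does in the weak feedback regime. If $z>\sqrt N$ the claim is trivial. Otherwise put $\zeta=\alpha z/\sqrt N\le\alpha$.

Suppose first that $h>0$. For the initial value $X_0-\zeta$, let $\Lambda'$ be the physical solution and let $\ell'$ be the scheme with defect $2\zeta$. Put $U=\Lambda'+\zeta$ and $V=\ell'+\zeta$. Then
$$U_t=\alpha\mathbb P(\tau_U\le t)+\zeta,\qquad V_{t_n}=\alpha\mathbb P(\sigma_V<t_n)-\zeta,$$
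where $\tau_U=\inf\{t:X_t\le U_t\}$ and $\sigma_V=\min\{t_k:X_{t_k}\le V_{t_k}\}$.

The induction used for (5) shows that $V\le\Lambda^h$, and that $\Lambda^{h'}\le U$ for every step size $h'$. Letting $h'\to0$ and using right-continuity gives $V\le\Lambda\le U$.

The Dvoretzky–Kiefer–Wolfowitz–Massart inequality [12] states that an empirical distribution function of $N$ independent samples has uniform error above $z/\sqrt N$ with probability at most $2e^{-2z^2}$. Apply it to $\tau_U$ and to $\sigma_V$. With probability at least $1-4e^{-2z^2}$,
$$\frac\alpha N\#\{i:\tau_U^i\le t\}\le U_t\quad\text{for all }t,\qquad\frac\alpha N\#\{i:\sigma_V^i<t_n\}\ge V_{t_n}\quad\text{for all }n.\tag{15}$$
On this event, the same induction gives $V\le\Lambda^{h,N}\le U$. Both claims now follow from Corollary 9 applied to $\Lambda'$ and $\ell'$.

For $h=0$, construct $V$ with step $h'=z^2/N$. On the event (15), induction gives $V\le\Lambda^{h',N}\le\Lambda^{0,N}$. The empirical version of (1) defines a monotone map on the complete lattice of nondecreasing right-continuous functions with values in $[0,\alpha]$. By (15), this map sends $U\wedge\alpha$ below itself. By the Knaster–Tarski theorem (used for this problem in [7]), its least fixed point satisfies $\Lambda^{0,N}\le U$. We conclude as before. ∎

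## 7. Optimality and critical densities

Here $X_0\ge0$ and $\varepsilon=0$. The lower bounds come from a limit on the speed of the scheme.

**Lemma 10.** Suppose that $G(x):=\alpha\mathbb P(X_0\le x)\le x$ on $[0,x_0]$, where $x_0>0$. For small $h$,
$$\Lambda_t^h\le t/\sqrt h\qquad\text{for }0\le t\le x_0\sqrt h/2.$$

*Proof.* We use induction. Suppose that $t_n\le x_0\sqrt h/2$ and $\ell_k\le k\sqrt h$ for $k\le n$. Put $\xi=\max_{r\le t_n}(r/\sqrt h-B_r)$. Then
$$\ell_{n+1}\le\mathbb EG(\xi)\le\mathbb E\xi+\alpha\mathbb P(\xi>x_0).$$
By time reversal, $\xi-(n\sqrt h-B_{t_n})$ is stochastically dominated by the all-time maximum of a Brownian motion with drift $-1/\sqrt h$. That maximum has mean $\sqrt h/2$, so $\mathbb E\xi\le(n+\frac12)\sqrt h$.

By the reflection principle, $\alpha\mathbb P(\xi>x_0)\le2\alpha e^{-x_0/(4\sqrt h)}\le\sqrt h/2$ for small $h$. Hence $\ell_{n+1}\le(n+1)\sqrt h$. ∎

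**Proof of Theorem 1(d).** For the uniform law, (2) gives $\Lambda\equiv\alpha$ on $[0,\infty)$. Put $u=\alpha\sqrt h/2$. By Lemma 10, $\Lambda^h\le\alpha/2$ on $[0,u]$. This gives the $L^1$ lower bound.

For $t\ge u$ and small $h$, the following three independent events together imply $\sigma>t$:

* $X_0\ge\alpha-\sqrt u$;
* $B>-\sqrt u$ on $[0,u]$ and $B_u\ge2\sqrt u$;
* $B-B_u>-\sqrt u$ on $[u,t]$.

Their probabilities are $\sqrt u/\alpha$, a positive absolute constant, and at least $c\sqrt{u/t}$. Hence $\alpha-\Lambda^h_t\ge c'\sqrt{h/t}$.

Take $t=\theta h^{1/3}$ with $\theta^{3/2}<c'$. For small $h$ we have $t\ge u$ and $\Lambda_0>\Lambda^h_t+t$. Thus $d_L(\Lambda,\Lambda^h)\ge\theta h^{1/3}$. ∎

**Proof of Theorem 4.** *A density bound.* We argue as in [2, Proposition 2.2]. Put $g=\alpha f$, extended by zero to negative arguments, and let $g_t(x)=\mathbb Eg(x+B_t)$ and $\delta=x_0/3$. For $x\in(0,\delta]$,
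$$1-g_t(x)\ge\mathbb P(B_t<-\delta)+\psi(x)\,\mathbb P(0\le B_t\le2\delta)-\|g\|_\infty\mathbb P(B_t>2\delta).$$
We have $\psi\le1$, and $\mathbb P(B_t>2\delta)=o(\mathbb P(B_t>\delta))$ as $t\to0$. Also $\Lambda_0=0$ by (2). So we can choose $T_0>0$ with $\Lambda_{2T_0}<\delta$ and
$$g_t\le1-\psi/2\quad\text{on }(0,\delta],\qquad0<t\le2T_0.\tag{16}$$
By (2) and (16), $\Lambda$ has no jumps on $[0,2T_0]$. Hence $F=0$ on $[0,\Lambda_{2T_0})$, by (13).

*Upper bound.* Let $h,t\le T_0$, and choose $M$ with $t_{M-1}\le t<t_M=T$. Put $b=\Lambda_T$ and $w=b-\ell_{M-1}$, so that $\Lambda_t-\Lambda_t^h\le w\le b$. We may assume $w>0$.

Apply Proposition 7 with $\phi=1$. The expectation in (9) is nonnegative because $\Phi$ is convex and $\tau\le\sigma$. Adding (8) and (9) gives
$$\int_{\ell_{M-1}}^b|p_M|\le5b\mu\le4b\sqrt h .$$
On $[b-w/2,b]$, (16) gives $p_M'\le-1+g_T\le-\psi(b/2)/2$. A function with slope at most $-\kappa$ on an interval of length $l$ has $L^1$ norm at least $\kappa l^2/4$ there. Therefore $w^2\psi(b/2)\le128\,b\sqrt h$. Since $\psi(x)/x$ is nondecreasing,
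$$\Psi(w/2)\le\frac w4\,\psi(w/2)\le\frac{w^2\psi(b/2)}{4b}\le32\sqrt h .$$
This is the stated bound. For $\psi(x)=c_1x^\nu$ it is $O(h^{1/(2\nu+2)})$.

*Lower bound.* Now $1-g(x)\le Cx^\nu$ for all $x>0$. As in [10], we use the martingale $e^{-\lambda X_t-\lambda^2t/2}$, which is bounded up to $\tau$. Optional stopping and (13) give, for $\lambda\ge1$,
$$\alpha\mathbb E\big[e^{-\lambda X_\tau}(1-e^{-\lambda^2\tau/2})\big]\le\alpha e^{-\lambda\Lambda_{2T_0}}+\int_0^\infty e^{-\lambda x}(1-g(x))\,dx\le C\lambda^{-\nu-1}.$$
For small $t>0$, put $y=\Lambda_t>0$ and $\lambda=1/y$. The event $\{y<X_\tau<2y\}$ has probability $y/\alpha$ and forces $\tau>t$. Thus
$$1-e^{-t/(2y^2)}\le Cy^\nu.$$
Since $y\to0$ as $t\to0$, it follows that $\Lambda_t\ge ct^{1/(\nu+2)}$ for small $t$.

Take $t=\theta h^{(\nu+2)/(2\nu+2)}$, which is $o(\sqrt h)$. By Lemma 10,
$$\Lambda_t-\Lambda^h_t\ge\big(c\,\theta^{1/(\nu+2)}-\theta\big)\,h^{1/(2\nu+2)}.$$
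The coefficient is positive for small fixed $\theta>0$. ∎
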